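# The Threshold for Estimating the Number of Communities in the Stochastic Block Model with Bounded Degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of the number of communities in the Stochastic Block Model (SBM) with edge probabilities $tS_{ab}/n$. For arbitrary community proportions and any positive matrix $S$, we prove that there is a sharp finite threshold in $t$, and that the penalized Krichevsky–Trofimov estimator attains it. Above the threshold this estimator is strongly consistent. Below it no estimator is consistent. The converse rests on a dichotomy for arbitrary pairs of positive block models: if they cannot be distinguished with exponentially small error, then lowering the degrees by any constant factor makes them mutually contiguous. Results of this kind were, as far as we know, available only when one of the two models is the Erdős–Rényi graph.

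## I. Introduction

This paper asks how sparse a network can be if its number of communities is still to be estimated consistently. We work with the SBM of [1], in which each node carries a hidden label and two nodes are joined with a probability determined by their labels.

Likelihood methods have been analyzed when the degrees diverge. Wang and Bickel [2] treated degrees growing faster than $\log n$. Cerqueira and Leonardi [3] introduced the Krichevsky–Trofimov (KT) estimator, which needs no upper bound on the order, and studied it for degrees diverging arbitrarily slowly. Cerqueira, Leonardi and Matias [4] recently completed the underestimation argument of these works and extended it to maximum likelihood with a logarithmic penalty. Whether consistency is possible with bounded degrees is the closing question of [3].

Some sufficient conditions are known for bounded degrees. Abbe and Sandon [5] recover the communities without knowing their number when the degree is a large constant and a lower bound on the proportions is given. When all communities have the same expected degree, the non-backtracking and Bethe–Hessian spectra count the eigenvalues of the model above the Kesten–Stigum bound [6]–[9]. This count can be smaller than the number of communities.

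The known sharp converses concern testing against the Erdős–Rényi graph. Contiguity was studied in [10] for two communities, and in [11], [12] for more. The closest result to ours is by Mossel, Sly and Sohn [13], who proved contiguity with the Erdős–Rényi graph up to the weak recovery threshold. Model selection requires more, since the competing smaller model may itself have detectable communities. Its likelihood is then a partition function, and the second moment computations of these works are unavailable. The question of when two sparse kernels give essentially the same random graph goes back to Bollobás and Riordan [14]. Intermediate phases in hierarchical models are discussed in [15].

Our main result identifies the limit of consistent estimation for every positive connectivity matrix, with no assumption on symmetry, degrees or rank. The KT estimator reaches this limit, also when it lies below the Kesten–Stigum bound. The main step is a contiguity theorem for two arbitrary positive block models.

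The proof uses the cavity method at precision $1/n$, in the spirit of Talagrand [16] and of El Alaoui, Krzakala and Jordan [17] for dense models. The use of weak side information to decouple a posterior is taken from [18], [19], and the comparison of channels from [20]. We never need to identify the relevant fixed point of belief propagation. We show that its linearization is nondegenerate for generic side information, and this suffices.

Section II fixes the notation and Section III states the results. Section IV proves the contiguity theorem and Section V the threshold theorem. Section VI lists open problems, and the Appendix contains auxiliary proofs.

## II. The Stochastic Block Model

Let $\Theta^k$ be the set of pairs $(\pi,P)$, where $\pi$ is a probability vector on $[k]$, possibly with zero entries, and $P\in[0,1]^{k\times k}$ is symmetric. Give $n$ nodes independent labels with law $\pi$, and join nodes with labels $a,b$ independently with probability $P_{ab}$. The law of the resulting graph $G$ is $\mathbb P^n_{\pi,P}$.

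A *model* is a fixed pair $\theta=(\pi,S)$, with all $\pi_a>0$ and $S$ symmetric and nonnegative. We write $\mathbb P^n_\theta=\mathbb P^n_{\pi,S/n}$ and $t\theta=(\pi,tS)$. The *order* of $\theta$ is the number of distinct rows of $S$. The model is *positive* if all $S_{ab}>0$.

A partition of the labels is a surjection $\phi:[k]\to[j]$. Let $\psi:\mathbb R^k\to\mathbb R^j$ sum the coordinates in each class. Let $\mathcal V_\phi$ be the space of vectors $x$ such that $x_a/\pi_a$ is constant on classes. Then $\psi$ maps $\mathcal V_\phi$ bijectively onto $\mathbb R^j$, and we call the inverse the *lift*.

The partition is *equitable* if, for each class $B$, the sum $\sum_{c\in B}S_{ac}\pi_c$ depends only on the class of $a$. In that case
$$\bar S_{ab}=\frac{1}{\pi(B)}\sum_{c\in B}S_{ac}\pi_c,\qquad b\in B,$$
is symmetric and depends only on the classes of $a$ and $b$. The *quotient* $(\pi,\bar S)$ has order at most $j$, and the rows of $S-\bar S$ are orthogonal to $\mathcal V_\phi$.

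We write $D(P\|Q)$ for the Kullback–Leibler divergence and $\operatorname{aff}(P,Q)=\int\min(dP,dQ)$ for the smallest total error of a test. Two sequences of laws are *close* if their affinity is $e^{-o(n)}$. They are *mutually contiguous* if they have the same sequences of events of vanishing probability. An event is *negligible* if its probability is at most $e^{-cn}$ for some $c>0$ and all large $n$. These terms always refer to the sequence of values of $n$ under consideration. The letters $c,C$ denote positive constants that may change from line to line.

## III. The KT order estimator and its threshold

Let $\mathrm{KT}_k(G)$ be the average of $\mathbb P^n_{\pi,P}(G)$ under a Dirichlet$(\frac12,\dots,\frac12)$ prior on $\pi$ and independent Beta$(\frac12,\frac12)$ priors on the $P_{ab}$, $a\le b$. For a fixed $\zeta>0$, the estimator of [3] is
$$\hat k_{\rm KT}=\operatorname*{arg\,max}_{1\le k\le n}\{\log \mathrm{KT}_k(G)-\operatorname{pen}(k,n)\},\qquad \operatorname{pen}(k,n)=\sum_{i=1}^{k-1}\frac{i(i+2)+1+\zeta}{2}\log n. \tag{1}$$
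We use one result from that paper.

**Proposition 1** ([3, Proposition 1]). *For $n\ge\max(4,k)$ and every $G$,*
$$\mathrm{KT}_k(G)\le\sup_{\Theta^k}\mathbb P^n_{\pi,P}(G)\le e^{k(k+1)+1}\,n^{(k(k+2)-1)/2}\,\mathrm{KT}_k(G).$$

Fix a positive model $\theta=(\pi,S)$ with $k_0\ge2$ labels and order $k_0$. Define
$$t_\ell=\sup\Big\{t\ge0:\ \limsup_{n\to\infty}\frac1n\log\sup_{(\pi',P')\in\Theta^\ell}\operatorname{aff}\big(\mathbb P^n_{t\theta},\mathbb P^n_{\pi',P'}\big)=0\Big\},\qquad t^*=t_{k_0-1}. \tag{2}$$

**Theorem 2** (Threshold). *Let $1\le\ell<k_0$ and $t>0$.*

*(a) If $t>t_\ell$, then $\{\hat k_{\rm KT}\le\ell\}$ is negligible under $\mathbb P^n_{t\theta}$. If $t>t^*$, then $\hat k_{\rm KT}=k_0$ eventually almost surely.*

*(b) If $t<t_\ell$, there is a positive model $\theta'$ of order at most $\ell$ such that $\mathbb P^n_{t\theta}$ and $\mathbb P^n_{\theta'}$ are mutually contiguous along a subsequence. Hence every estimator $\tilde k$ with $\mathbb P^n_{\theta'}(\tilde k>\ell)\to0$ satisfies*
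$$\limsup_n\mathbb P^n_{t\theta}(\tilde k\le\ell)=1.$$
*In particular, if $t<t^*$, there is a positive model $\theta'$ of smaller order such that no estimator is consistent at both $t\theta$ and $\theta'$.*

*(c) We have $t_\ell>0$ if and only if $\theta$ has an equitable partition with at most $\ell$ classes. Moreover, with $d_S=\min_{a\ne b}\max_c|\sqrt{S_{ac}}-\sqrt{S_{bc}}|$,*
$$t^*\le\frac{128\,k_0^2\log k_0}{(d_S\min_a\pi_a)^2}. \tag{3}$$

Thus $t^*=0$ whenever the only equitable partition is the one into singletons, for example when the expected degrees of the communities are distinct. Since $\hat k_{\rm KT}$ does not overestimate (Section V-A), the theorem also gives $\liminf_n\hat k_{\rm KT}=\ell$ almost surely for $t_{\ell-1}<t<t_\ell$, where $t_0=0$. No estimator that avoids overestimation has a larger lower limit.

Part (b) comes from the following result.

**Theorem 3** (Contiguity). *Let $\theta,\theta'$ be positive models of any orders. Suppose that $\mathbb P^n_\theta$ and $\mathbb P^n_{\theta'}$ are close along a sequence $\mathcal N$, as happens if their divergence is $o(n)$. Then, for every $t\in(0,1)$, the laws $\mathbb P^n_{t\theta}$ and $\mathbb P^n_{t\theta'}$ are mutually contiguous along $\{\lfloor\sqrt t\,n\rfloor:n\in\mathcal N\}$. In particular, closeness along all integers gives contiguity along all integers.*

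As an example, take the symmetric model: $\pi$ is uniform, $S_{aa}=p$ and $S_{ab}=q$ for $a\ne b$, with $p\neq q$ both positive. Its weak recovery threshold $t_{\rm rec}$ is the infimum of the $t$ for which some estimator $\hat\sigma$ of the labels $\sigma$ satisfies
$$\liminf_n\ \mathbb E\max_{a,b}\Big|\frac1n\sum_u\mathbf 1\{\hat\sigma_u=b\}\Big(\mathbf 1\{\sigma_u=a\}-\frac1{k_0}\Big)\Big|>0 .$$

**Corollary 4.** *In the symmetric model, $t_1=\dots=t_{k_0-1}=t_{\rm rec}$.*

For $k_0=2$ this gives $t^*=2(p+q)/(p-q)^2$, by [10], [21], [22]. For $k_0\ge5$ and suitable $p,q$, the value $t_{\rm rec}$ is strictly below the Kesten–Stigum bound [11]. The KT estimator is then consistent beyond the range covered by [6]–[9].

## IV. Proof of the Contiguity Theorem

The proof has two stages. After the preparations in Subsections A and B, Subsection C shows that close models share a quotient, and remain close when weak information on its classes is revealed. Subsection D improves their divergence from $o(n)$ to $O(1)$.

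We work with Poisson versions of the model, called *experiments*. An experiment has $N\sim\text{Poisson}(n)$ nodes, where $n$ may be real. Their labels $\sigma_u$ are independent with law $\pi$, and are identified with unit vectors of $\mathbb R^k$. For each matrix in a list $S^1,\dots,S^E$, nodes $u\ne v$ are joined by a Poisson number of edges of type $e$, with mean $S^e_{\sigma_u\sigma_v}/n$. The types are observed.

An experiment may also carry Gaussian channels. The channel of strength $\varepsilon$ for a partition $\phi$ shows, at each node, the path
$$Y_u(r)=r\,\psi\sigma_u+B_u(r),\qquad r\le\varepsilon,$$
where the $B_u$ are independent Brownian motions. The channel for the partition into singletons is called *fine*, and its strength is denoted by $h$. We write $\mathcal X(S^1,\dots,S^E;\varepsilon)$ for the law of the observation $X$. The experiment is positive if all its matrices are.

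The posterior law of the labels is $\mu$, and $\langle\cdot\rangle$ is the average over independent samples from $\mu$. Covariances refer to $\mu$. We put $m_u=\langle\sigma_u\rangle$ and $\xi_u=\sigma_u-m_u$. Primes denote the same objects computed for a second experiment.

### A. Rigidity of the posterior

The *edit distance* between two configurations $(X,\sigma)$ is the least cost of turning one into the other, up to renaming the nodes. Inserting or deleting an edge, or an isolated node with $Y_u=0$, costs $1$. Moving an endpoint $Y_u(\varepsilon)$ costs the length of the move. Only these endpoints enter the posterior.

**Lemma 5.** *Let $\Psi(X,\sigma)$ be Lipschitz for the edit distance, with constant $O(1+N/n)$. For every $\gamma>0$, the event $|\Psi-\mathbb E\Psi|>\gamma n$ is negligible.*

The proof is in the Appendix. Applying the lemma to the distance from an event gives the *blow-up property*: if an event has probability $e^{-o(n)}$, then being at distance more than $\gamma n$ from it is negligible.

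We recall three standard facts. If $A$ is a function of the labels and of the observations already made, and $P,Q$ carry channels with values in the same space, then [23], [24]
$$\frac{d}{d\varepsilon}\mathbb E\operatorname{Var}(A\mid X)=-\mathbb E\sum_u|\operatorname{Cov}(\psi\sigma_u,A)|^2, \tag{4}$$
$$\frac{d}{d\varepsilon}D(P\|Q)=\frac12\,\mathbb E_P\sum_u|\psi m_u-\psi'm'_u|^2. \tag{5}$$
Also, for every event $\mathcal E$,
$$Q(\mathcal E)\ge\exp\{-(D(P\|Q)+1)/P(\mathcal E)\}. \tag{6}$$

For positive experiments, Lemma 5 applies to $\log(dP/dQ)$, which concentrates around $D(P\|Q)$ under $P$ and around $-D(Q\|P)$ under $Q$. If $P$ and $Q$ are close, the two typical events meet, so both divergences are $o(n)$. The converse follows from $\operatorname{aff}(P,Q)\ge\frac12e^{-D(P\|Q)}$.

By (6), if $P$ and $Q$ are positive and close, then $Q$-negligible events have $P$-probability $o(1)$. Adding log-likelihood ratios then shows that *closeness is transitive among positive experiments*.

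A vector $f\in\mathbb R^k$ is *invisible* if, for every $\gamma>0$, the event $|\sum_uv_u\,f\cdot\sigma_u|>\gamma n$ is negligible, uniformly over all randomized estimators $v(X)\in[-1,1]^N$. The invisible vectors form a subspace.

An observation $X$ is *$(\gamma,c)$-rigid* if every probability measure $\tilde\mu\le e^{cn}\mu$ has means $\tilde m_u$ with $\sum_u|\tilde m_u-m_u|^2\le\gamma n$. An experiment is *rigid* if for each $\gamma$ there is $c>0$ for which this fails only on a negligible event.

By conditioning $\mu$ on a deviation event, we see that in a rigid experiment, outside a negligible event,
$$\mu\Big(\Big|\sum_uv_u\cdot\xi_u\Big|>\gamma n\Big)\le e^{-cn}\qquad\text{for all $v$ with }\max_u|v_u|\le2, \tag{7}$$
where $c=c(\gamma)$.

In a positive experiment with $N\le2n$, edits of total cost $c'n$ change the posterior law of the surviving labels by a factor $e^{O(c')n}$. This gives the following stability property.

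**(R)** *If $X$ is $(\gamma,c)$-rigid and $c'$ is small enough, then every observation within distance $c'n$ of $X$ is $(5\gamma,c/2)$-rigid. On the common nodes, its posterior means are within squared distance $\gamma n$ of those of $X$.*

**Lemma 6.** *Consider a positive experiment with a channel of strength $\varepsilon>0$ for $\phi$, in which $\mathcal V_\phi^\perp$ is invisible. Suppose that the nondecreasing functions $q_n(\varepsilon)=n^{-1}\mathbb E\sum_u|\psi m_u|^2$ converge to a function $q$ continuous at $\varepsilon$. Then the experiment is rigid. Along a subsequence, there is a probability measure $\nu$ on $\mathcal V_\phi$ such that the empirical law of the $m_u$ lies in any given neighborhood of $\nu$ outside a negligible event.*

*Proof.* Let $\sigma^*$ be the true labels. Let $Z(X)$ be the likelihood ratio with respect to the law in which the channel is pure noise, and put $F_n(\varepsilon)=n^{-1}\mathbb E\log Z$. As in (5), $F_n'=q_n/2$.

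For $|x|<\varepsilon$, let $X_x$ be obtained by adding $x\psi\sigma^*_u$ to each endpoint $Y_u(\varepsilon)$. Then
$$\Big\langle\exp\Big(x\sum_u\psi\sigma_u\cdot\psi\sigma_u^*\Big)\Big\rangle=\frac{Z(X_x)}{Z(X)} .$$
By Gibbs' inequality, $\mathbb E\log Z(X_x)$ is at most the divergence of the law of $X_x$ from the reference law, which is $nF_n((\varepsilon+x)^2/\varepsilon)$. For small fixed $x$ of either sign, the logarithm of the display therefore has mean at most $n(xq(\varepsilon)+\gamma|x|/4)$ for large $n$. By Lemma 5 and Markov's inequality, for a posterior sample $\sigma$ the event
$$\Big|\frac1n\sum_u\psi\sigma_u\cdot\psi\sigma_u^*-q(\varepsilon)\Big|>\gamma$$
is negligible.

Consider the inner product $(x,x')=\psi x\cdot\psi x'+\sum_f(f\cdot x)(f\cdot x')$ on $\mathbb R^k$, where $f$ runs over a basis of $\mathcal V_\phi^\perp$. Since $\sigma$ is a randomized estimator, invisibility gives the same statement for $n^{-1}\sum_u(\sigma_u,\sigma_u^*)$.

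Given $X$, the pair $(\sigma,\sigma^*)$ has law $\mu\otimes\mu$. So, for small $c$ and outside a negligible event, any two probability measures bounded by $e^{cn}\mu$ have means satisfying $|n^{-1}\sum_u(\tilde m_u,\hat m_u)-q(\varepsilon)|\le2\gamma$. Expanding $\sum_u(\tilde m_u-m_u,\tilde m_u-m_u)$ proves rigidity.

By compactness, along a subsequence there is $\nu$ each of whose neighborhoods contains the empirical law with probability bounded below. The blow-up property and (R) give the asserted convergence. Finally, the estimator $v_u=f\cdot m_u$ shows that $\int(f\cdot m)^2d\nu=0$ for every invisible $f$. ∎

For the fine channel, the invisibility hypothesis of Lemma 6 is vacuous.

**Lemma 7.** *Let $m^h_u$ be the posterior means after adding a fine channel of strength $h$. For any kind of observation, an invisible $f$ satisfies*
$$\lim_{h\downarrow0}\limsup_n\frac1n\,\mathbb E\sum_u(f\cdot m_u^h)^2=0. \tag{8}$$
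*In a positive experiment, (8) implies that $f$ is invisible.*

*Proof.* Assume $|f|\le1$. If (8) fails, then for infinitely many $n$ the estimator $v_u=f\cdot m_u^h$ achieves $\sum_uv_uf\cdot\sigma_u>\gamma n$ with probability at least $p$, where $\gamma,p>0$ do not depend on $h$. Feed this estimator pure noise in place of the fine channel. By (6), it still succeeds with probability at least $\exp\{-(hn/2+1)/p\}$. As $h$ is arbitrary, $f$ is not invisible.

Conversely, assume (8). From any subsequence extract another, and a small $h$, to which Lemma 6 applies with the fine channel. Outside a negligible event we have $\sum_u|f\cdot m_u^h|\le\gamma n$. Now (7) bounds $|\sum_uv_uf\cdot\sigma_u|$ by $2\gamma n$, uniformly over estimators. ∎

### B. Adding a node

Let $X^+$ be $X$ with one more node, called $0$. Mecke's formula states that
$$\mathbb E\,\frac1n\sum_u\Phi(u,X)=\mathbb E\,\Phi(0,X^+)$$
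for functions $\Phi$ invariant under renaming of the nodes.

The new data form a *star* $\omega$. It consists of the edges $(e_i,u_i)_{i\le d}$ at $0$, given by type and endpoint, and of the Gaussian observations at $0$. Let $y_a$ be the log-likelihood ratio of the latter, under label $a$, against pure noise.

Let $\Omega$ be the reference law under which these observations are pure noise and each pair $(e,u)$ occurs an independent Poisson$(1/n)$ number of times. For $x=(x_u)$, put $\rho(x)=n^{-1}\sum_ux_u$ and
$$L_a(x)=\pi_a\exp\Big\{y_a+\frac{EN}{n}-\sum_e(S^e\rho(x))_a\Big\}\prod_{i\le d}(S^{e_i}x_{u_i})_a,\qquad L=\sum_aL_a. \tag{9}$$
Given $X$, the star has density $\langle L(\sigma)\rangle$ with respect to $\Omega$. The posterior mean at the new node is $m_0=(\langle L_a\rangle/\langle L\rangle)_a$. Its belief propagation approximation is
$$T=\big(L_a(m)/L(m)\big)_a .$$

Put $H=e^{1+d+|y|}$, which has bounded moments of all orders when $N\le2n$. On that event, $L_a$, $1/L_a$ and the first derivatives of $L_a$ in $\rho$ and in the inputs $x_{u_i}$ are at most $H^C$. For two posterior samples and a function $f$ of the labels, define
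$$R=\frac1N\sum_u\xi^1_u\cdot\xi^2_u,\qquad\kappa^2=\langle R^2\rangle,\qquad[f]_r^2=\langle f(\sigma^1)f(\sigma^2)R^r\rangle .$$
Note that $|R|\le2$. Let $L_a^{(r)}$ be the part of degree $r$ in $\xi$ of $L_a(m+\xi)$. The next bound is proved in the Appendix.

**Lemma 8.** *For each $p$ there is $C$ such that, if $n/2\le N\le2n$ and $r\ge1$,*
$$\big\|H^p\langle fL_a^{(r)}\rangle\big\|_{L^2(\Omega)}\le C^r[f]_r/\sqrt{r!}.$$

Since $[1]_1=0$ and $[1]_r\le2^{r}\kappa$ for $r\ge2$, we get
$$\big\|H^p\big(\langle L_a\rangle-L_a(m)\big)\big\|_{L^2(\Omega)}=O(\kappa). \tag{10}$$
If one prescribed edge $(e,u)$ is added to the star, (10) holds with $O(\sqrt\kappa)$, uniformly in $u$. This follows by taking $f=(S^e\sigma_u)_a$.

In a rigid experiment $\kappa\to0$, by (7). By Mecke's formula, the measure of Lemma 6 then satisfies
$$\int F\,d\nu=\mathbf E[L\,F(T)]. \tag{11}$$
Here $\mathbf E$ refers to the limiting star. It has a Poisson(1) number of edges of each type, with independent inputs $m_i\sim\nu$, and $\rho=\pi$, $N/n=1$.

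**Lemma 9.** *Let $(\pi,S)$ be positive. Along a subsequence, there is an equitable partition $\phi$ such that the invisible vectors of $\mathcal X(S)$ are exactly $\mathcal V_\phi^\perp$. Moreover, there are strengths $h_i\downarrow0$ of the fine channel to which Lemma 6 applies, with limits $\nu_i$, such that $M=\lim_i\int mm^{\mathsf T}d\nu_i$ exists. Rows $a$ and $b$ of $SM$ agree if and only if $\phi(a)=\phi(b)$.*

We call $\phi$ the *visible partition*.

*Proof.* Choose the $h_i$ by Helly's theorem and a diagonal argument, in such a way that $\nu_i\to\nu_0$. Let $\mathcal V$ be the span of the support of $\nu_0$, which is also the range of $M$. By Lemma 7, the invisible subspace is $\mathcal V^\perp$.

The measure $\nu_0$ satisfies (11) with $y=0$. Hence $\mathcal V$ is spanned by the vectors
$$\Big(\pi_ae^{-(S\pi)_a}\prod_{i\le d}(Sm_i)_a\Big)_a,\qquad d\ge0,\quad m_i\in\operatorname{supp}\nu_0 .$$
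The unital algebra of functions on $[k]$ generated by $S\mathcal V$ consists of all functions constant on the classes of some partition $\phi$. Since $\pi=\int m\,d\nu_0\in\mathcal V$, the function $e^{-S\pi}$ is an invertible element of this algebra. Thus $\mathcal V=\mathcal V_\phi$.

The elements of $S\mathcal V_\phi$ are therefore constant on classes, which means that $\phi$ is equitable. They also separate the classes, which is the last assertion. ∎

### C. A common quotient

*Thinning* keeps each node with probability $\alpha$ and each edge with probability $\beta$. It replaces $(n,S)$ by $(\alpha n,\alpha\beta S)$, and we keep the old names for the new parameters.

**Proposition 10.** *Let $(\pi,S)$ be positive, let $(\pi',S')$ be a model with $k'$ labels, and suppose that $\mathcal X(S)$ and $\mathcal X(S')$ are close. The following hold along a subsequence.*

*(a) For some $\tau<1$, as near to $1$ as we wish, the visible partition of $(\pi,\tau S)$ has at most $k'$ classes.*

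*(b) After a thinning with $\alpha,\beta$ as near to $1$ as we wish, $\mathcal X(S)$ is close to $\mathcal X(S'')$ for some positive model $(\pi',S'')$.*

*(c) Suppose that $S'$ is positive. After such a thinning, the two models have equitable partitions $\phi,\phi'$ onto $[j]$ with the same class probabilities and the same $\bar S$. There is $\eta>0$ such that, for $1-\eta<s<1$ and $\varepsilon\le\eta$, the experiments*
$$\mathcal X(sS,(1-s)S;\varepsilon),\qquad\mathcal X(sS,(1-s)\bar S;\varepsilon),\qquad\mathcal X(sS',(1-s)\bar S;\varepsilon), \tag{12}$$
*with channels for $\phi,\phi,\phi'$ respectively, are close. Moreover, $\mathcal V_\phi^\perp$ is invisible in the first two and $\mathcal V_{\phi'}^\perp$ in the third.*

The proof manufactures side information from a small part of the graph. It uses the following comparison, proved in the Appendix.

**Lemma 11.** *Let $\mathsf W$ be a channel with input $[j]$ and linearly independent rows, and let $\mathsf N$ be a positive stochastic $j\times j$ matrix. Let $\mathsf W_\eta$ output a Gaussian observation of strength $\eta$ and a Poisson$(\eta)$ number of independent outputs of $\mathsf N$. Suppose that the class of each node is observed through $\mathsf W$, along with any other data. For small $\eta$, replacing $\mathsf W$ by $\mathsf W_\eta$ preserves the closeness of two laws and does not increase $\mathbb E(f\cdot m_u)^2$.*

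*Proof of Proposition 10.* The invisible subspace of $\mathcal X(\tau S)$ decreases with $\tau$. Apply Lemma 9 on a large finite grid near $1$. We find $\tau<\tau_+<1$ at which the visible partitions of $\tau S$ and $\tau_+S$ coincide, and likewise for $S'$ if it is positive. Let $\phi:[k]\to[j]$ and $M$ be given by Lemma 9 for $\tau S$.

*Step 1: simulated counts.* Split $\mathcal X(\tau_+S)$ into graphs $G$ and $G^\circ$ with matrices $\tau S$ and $(\tau_+-\tau)S$. Let $U$ contain each node independently with a small probability $\delta$. Let $v_w$ be the posterior mean at $w$ computed from $G$ and a fine channel of strength $h$, but with pure noise substituted for the output of that channel.

Give each edge of $G^\circ$ from $u\notin U$ to $w\in U$ an independent mark with law $v_w$. Let $c_u\in\mathbb N^k$ count the marks at $u$. Given $(\sigma,G,U)$ and the noise, the $c_u$ are independent Poisson vectors. The mean of $c_u$ is row $\sigma_u$ of
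$$\hat\lambda=(\tau_+-\tau)\,S\,\frac1n\sum_{w\in U}\sigma_wv_w^{\mathsf T}.$$

Put $\lambda=\delta(\tau_+-\tau)SM$, a positive matrix. For each $\gamma>0$ we can choose $h$ so that, outside a negligible set of $(\sigma,G,U)$,
$$\mathbb P\big(|\hat\lambda-\lambda|\le\gamma\mid\sigma,G,U\big)\ge e^{-\gamma n}. \tag{13}$$
Indeed, with the genuine channel and $h=h_i$ small, the event fails only negligibly, by Lemma 6, (7) and Hoeffding's inequality for $U$. Substituting noise costs a divergence $hN/2$, so (6) gives (13).

Let $\mathcal Y$ consist of $G$ restricted to $U^c$, together with counts whose means are exactly the rows of $\lambda$. This channel depends only on the class of a node. Outside the negligible event $N+\sum_u|c_u|>Cn$, changing the means by $\gamma$ changes the density by a factor $e^{O(\gamma)n}$.

Consequently, up to a negligible term, the success probability of an estimator in $\mathcal Y$ is at most $e^{O(\gamma)n}$ times that of a randomized estimator in $\mathcal X(\tau_+S)$. As $\gamma$ is arbitrary, $\mathcal V_\phi^\perp$ is invisible in $\mathcal Y$.

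*Step 2: the same procedure under the second model.* By closeness, there is a measure of mass $e^{-o(n)}$ on $(G,G^\circ,\sigma,\sigma')$ whose marginals on $(G,G^\circ,\sigma)$ and $(G,G^\circ,\sigma')$ are dominated by the two models. Run the procedure of Step 1 under this measure. Define $\hat\lambda'$ as $\hat\lambda$, with $S',\sigma'$ in place of $S,\sigma$ and with the same $v$.

Restrict to $N\le2n$ and $|\hat\lambda-\lambda|\le\gamma$. By the pigeonhole principle, restrict further to $|\hat\lambda'-\lambda'_\gamma|\le\gamma$ for a bounded deterministic matrix $\lambda'_\gamma$, constant along a subsequence. By (13), the remaining mass is at least $e^{-2\gamma n}$.

The image of this measure on $(G|_{U^c},c)$ is at most $e^{O(\gamma)n}$ times each of two laws: the first model with count means $\lambda+\gamma$, and the second with count means $\lambda'_\gamma+\gamma$. These laws thus have affinity at least $e^{-O(\gamma)n}$.

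Let $\gamma\to0$ along a sequence with $\lambda'_\gamma\to\lambda'$. Hoeffding's inequality for the frequencies of the counts forces
$$\sum_a\pi_a\operatorname{Poi}(\lambda_a)=\sum_a\pi'_a\operatorname{Poi}(\lambda'_a).$$
Distinct Poisson laws are linearly independent. So $\lambda$ and $\lambda'$ have the same set of rows, with the same weights. This defines a surjection $\phi':[k']\to[j]$ and proves (a). In particular $\lambda'$ is positive, and letting $\gamma\to0$ shows that $\mathcal Y$ is close to its analogue $\mathcal Y'$, which has the same channel on the classes.

*Step 3: identification of $\phi'$ when $S'$ is positive.* If $a,b$ lie in one class of the visible partition of $\tau_+S'$, the difference of rows $S'_a-S'_b$ is invisible. The bound $e^{-2\gamma n}$ of Step 2, for arbitrarily small $\gamma$, then forces $\lambda'_a=\lambda'_b$. So that visible partition refines $\phi'$. Exchanging the models in (a), it has at most $j$ classes, and hence equals $\phi'$.

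The number of edges whose endpoints carry two given count vectors concentrates exponentially, under both $\mathcal Y$ and $\mathcal Y'$. After division by $n$, its two limits must agree. By linear independence again, the two quotients have the same $\bar S$.

*Step 4: changing the side information.* Rename the parameters so that $G|_{U^c}$ has law $\mathcal X(S)$. This is the thinning in the statement. By Lemma 11, we may replace the counts by a weak Gaussian channel and a Poisson number of noisy copies of each class. Choose $\mathsf N$ so near the identity that $\mathsf C=\mathsf N^{-1}\bar S\,\mathsf N^{-\mathsf T}$ is positive, where $\bar S$ is viewed as a $j\times j$ matrix.

Listed in random order, the copies belong to independent uniform nodes. Take a Poisson$(\bar xN^2\max\mathsf C/2n)$ number of consecutive pairs from this list. Join a pair of distinct nodes showing classes $A,B$ with probability $\mathsf C_{AB}/\max\mathsf C$. This produces edges with matrix $\bar x\bar S$. For small $\bar x$, the list runs out only on a negligible event.

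Hence, for some $\eta_0>0$, the experiments $\mathcal X(S,\eta_0\bar S;\eta_0)$ and $\mathcal X(S',\eta_0\bar S;\eta_0)$ are close, where in the second $\bar S$ is read through $\phi'$. By Step 1 and Lemmas 7 and 11, $\mathcal V_\phi^\perp$ is invisible in the first. If $S'$ is positive, then by symmetry $\mathcal V_{\phi'}^\perp$ is invisible in the second. For small $\eta$ these facts pass to (12), whose members are degraded versions of these two experiments.

*Step 5: the first two experiments in (12) are close.* Let $D(x,\bar x)$ be the divergence of $\mathcal X(sS,xS,\bar x\bar S;\varepsilon)$ from $\mathcal X(sS,x\bar S,\bar x\bar S;\varepsilon)$. Denote their posteriors by $\langle\cdot\rangle$ and $\langle\cdot\rangle'$, and abbreviate $S_{\sigma_u\sigma_v}$ to $S_{uv}$. With $\mathrm{kl}(a,b)=a\log(a/b)-a+b$, the chain rule gives
$$\partial_xD=\frac1n\mathbb E\sum_{u<v}\mathrm{kl}\big(\langle S_{uv}\rangle,\langle\bar S_{uv}\rangle'\big),\qquad\partial_{\bar x}D=\frac1n\mathbb E\sum_{u<v}\mathrm{kl}\big(\langle\bar S_{uv}\rangle,\langle\bar S_{uv}\rangle'\big).$$
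On the relevant range, $\mathrm{kl}(a,b)$ is comparable to $(a-b)^2$. With $\Delta=S-\bar S$, it follows that
$$\partial_xD\le C\,\partial_{\bar x}D+\frac Cn\,\mathbb E\sum_{u,v}\langle\Delta_{uv}\rangle^2 .$$

The last expectation equals $\mathbb E\sum_{u,v}\Delta_{\sigma^*_u\sigma^*_v}\Delta_{\sigma_u\sigma_v}$, where $\sigma$ is a posterior sample. It is $o(n^2)$, uniformly for $x\le1-s$ and $\bar x\le\eta_0$, because the rows of $\Delta$ are invisible.

Now $D(0,\bar x)=0$. Integrating along $\bar x=C(1-s-x)$ gives $D(1-s,0)=o(n)$, provided that $C\eta\le\eta_0$. This proves (c).

Finally, take $\varepsilon=0$ in (12) and forget the edge types. The three resulting experiments are positive even if $S'$ is not. Transitivity gives (b), with $S''=sS'+(1-s)\bar S$. ∎

### D. Bounded divergence

The main result of this subsection is the following.

**Proposition 12.** *In the situation of Proposition 10(c), there is $s\in(1-\eta,1)$ such that $D(\mathcal X(sS)\|\mathcal X(sS'))=O(1)$ along a subsequence.*

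Let $P$ and $Q$ be the last two experiments in (12). The data are always drawn from $P$, and $\mu,\mu'$ are the two posteriors computed from them.

*Choice of the channel.* Let $g$ range over a countable dense set of continuous compactly supported maps $\mathbb R^j\to\mathbb R^j$, and $\varepsilon_0$ over the rationals in $(0,\eta)$. Put
$$A=\sum_ug(Y_u(\varepsilon_0))\cdot\psi\sigma_u . \tag{14}$$
Whenever $A$ is considered, we add to $P$ a fine channel whose strength $h$ is observed and exponentially distributed with mean $n^{-1/2}$.

For rational $s$, consider the functions $q_n(\varepsilon)$ of the three experiments, and the functions $n^{-1}\mathbb E\operatorname{Var}(A\mid X)$ for $\varepsilon>\varepsilon_0$. Each sequence is monotone in $\varepsilon$ and bounded, so along a subsequence they all converge. Fix an irrational $\varepsilon\in(0,\eta)$ at which all the limits defined there are differentiable.

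From now on the strength of the channel is observed and uniform on $[\varepsilon,\varepsilon+\eta_n]$. If $\eta_n\to0$ slowly enough, (4) gives, for each $g$ and each $\varepsilon_0<\varepsilon$,
$$\frac1n\mathbb E\sum_{u,v}|\operatorname{Cov}(\psi\sigma_u,\psi\sigma_v)|^2=O(1),\qquad\frac1n\mathbb E\sum_u|\operatorname{Cov}(\psi\sigma_u,A)|^2=O(1). \tag{15}$$

*The good event.* By Lemma 6, the three experiments are rigid at strength $\varepsilon$. By closeness, $\mu'$ satisfies the rigidity bounds with $P$-probability tending to one.

By (5), the average of $n^{-1}\mathbb E\sum_u|\psi m_u-\psi'm'_u|^2$ over any fixed interval of strengths tends to $0$. The observations at strengths $\varepsilon$ and $\varepsilon+x$ are at distance $O(\sqrt x\,n)$, outside a negligible event. By (R), the same quantity therefore tends to $0$ at $\varepsilon$.

Thus $\psi m_u$ and $\psi'm'_u$ have the same limit law, which we call $\nu$. The same argument applies to the first two experiments in (12). The posterior of the first does not depend on $s$, so *$\nu$ does not depend on $s$*.

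Let $\mathcal D$ be the set of pairs $(m,m')$ that are the two lifts of one probability vector on $[j]$. We identify $\mathcal D$ with that simplex. By the blow-up property, (R) and (7), there is an event $\mathcal G$ of probability $1-O(e^{-n^{1/4}})$ on which the following hold uniformly: $N/n\to1$, the empirical law of $(m_u,m'_u)$ tends to $\nu$ on $\mathcal D$, and both posteriors satisfy
$$\kappa=o(1),\qquad\langle|R|^3\rangle\le o(1)\kappa^2+e^{-n^{1/4}} . \tag{16}$$
This remains true with the random strengths, since they amount to $o(n)$ edits. All quantities below have polynomially bounded moments, so the complement of $\mathcal G$ can be ignored.

*The linearized operators.* Put $\Gamma(m)=\operatorname{diag}(m)-mm^{\mathsf T}$. The derivatives of $T$ with respect to its $i$-th input and to $\rho$ are
$$J_i=\Gamma(T)\operatorname{diag}(S^{e_i}m_i)^{-1}S^{e_i},\qquad J_*=-\Gamma(T)\sum_eS^e. \tag{17}$$
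They are uniformly bounded. Consider the three *blocks*
$$\mathfrak f=\ker\psi,\qquad\mathfrak f'=\ker\psi',\qquad\mathfrak c=\Big\{x\in\mathbb R^j:\sum_Ax_A=0\Big\}.$$
Suppose that all inputs and $(\rho,\rho')$ are lifts of common vectors. By equitability, $(T,T')\in\mathcal D$. The derivatives for $P$ preserve $\mathfrak f$ and the lift of $\mathfrak c$. Those for $Q$ preserve $\mathfrak f'$ and the lift of $\mathfrak c$. The two actions on $\mathfrak c$ coincide.

For each block, define $K_1$ on finite measures $w$ on $\mathcal D$ with values in the block, and $K_2$ on finite measures $W$ with values in the symmetric matrices on the block, by
$$K_1w(F)=\sum_e\int\mathbf E_{e,m}\big[L\,F(T)\cdot J\,w(dm)\big]+\mathbf E\big[L\,F(T)\cdot J_*w(\mathcal D)\big],$$
$$K_2W(F)=\sum_e\int\mathbf E_{e,m}\big[L\operatorname{tr}\big(F(T)\,J\,W(dm)\,J^{\mathsf T}\big)\big].$$
Under $\mathbf E_{e,m}$, the limiting star has one additional edge of type $e$ and input $m$, and $J$ is the derivative in that input.

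**Lemma 13.** *The operators $K_1,K_2$ are compact for the total variation norm, and their ranges lie in $L^1(\nu)$. For all but finitely many $s$, neither has a nonzero fixed vector on $\mathfrak f$ or on $\mathfrak f'$.*

*Proof.* Shift the Gaussian endpoint by $\log(S^em)$, a vector indexed by the classes. This absorbs the additional edge in both $L$ and $T$, at the cost of a ratio of Gaussian densities.

Hence the image of a point mass at $m$ has a density with respect to the law of $T$ under the weight $L$, which is $\nu$ by (11). This density depends continuously on $m$ in $L^1(\nu)$. The image of the unit ball therefore lies in the closed convex hull of a compact set.

On $\mathfrak f$ and $\mathfrak f'$ the matrix $\bar S$ vanishes, so only the first edge type contributes. The weight of such an edge is proportional to $s$, and so is $J_*$. The rest of the star enters only through its output, whose law $\nu$ does not depend on $s$. So each operator is $s$ times a fixed compact operator, which has finitely many eigenvalues of modulus at least $1$. ∎

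Fix a rational $s$ outside the exceptional set.

A *field* assigns to each node a matrix $z_u=z_u(X)$ with columns in $\mathfrak f\oplus\mathfrak f'\oplus\mathfrak c$. We require it to be polynomially bounded and equivariant under renaming of the nodes. Put
$$\bar z=\frac1n\sum_uz_u,\qquad\|z\|^2=\mathbb E\frac1n\sum_u|z_u|^2 .$$
The field $z^+=z(X^+)$ may have additional columns, in which case $z$ is padded with zeros. Let $a_n\ge n^{-1/2}$ satisfy $\|z\|=O(a_n)$. We consider the conditions
$$z_0^+=\sum_{i\le d}J_iz_{u_i}+J_*\bar z+a_nB(m_0,m_0')+o(a_n)\quad\text{in }L^2, \tag{18}$$
$$\mathbb E\frac1n\sum_{u\ne0}|z_u^+-z_u|^2=o(a_n^2). \tag{19}$$
Here $B$ is continuous and vanishes in the old columns. The coefficients $J_i,J_*$ may be any uniformly bounded continuous functions of the Gaussian observations, the inputs and $(\rho,\rho')$ that reduce on $\mathcal D$ to the block-diagonal derivatives above.

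**Lemma 14.** *Assume (18) and (19), and let $\mathfrak b$ be a block on which $K_1$ has no nonzero fixed vector. Then every limit point $W$ of*
$$a_n^{-2}\,\mathbb E\frac1n\sum_uz_u^{\mathfrak b}(z_u^{\mathfrak b})^{\mathsf T}\delta_{\psi m_u}$$
*satisfies $W=K_2W+B^{\mathfrak b}(B^{\mathfrak b})^{\mathsf T}\nu$. In particular, if $B=0$ and $K_2$ has no nonzero fixed vector on $\mathfrak b$, then $\|z^{\mathfrak b}\|=o(a_n)$.*

*Proof.* On $\mathcal G$, by (10), averages over the star can be computed with $L(m),T,T'$ in place of $\langle L\rangle,m_0,m'_0$, and with inputs drawn from $\nu$. The error is $o(1)$, uniformly even when one edge is prescribed. Since $|\sum_iJ_iz_{u_i}|^2\le Cd\sum_i|z_{u_i}|^2$, this changes quadratic expressions in $z$ by $o(a_n^2)$.

*Support.* Let $\varpi$ be a limit of $a_n^{-2}\mathbb E\,n^{-1}\sum_u|z_u|^2\delta_{(m_u,m'_u)}$. Let $\mathcal D_0$ be the product of the two simplices. Let $\mathcal D_{\ell+1}$ be the closure of the set of outputs of limiting stars having one input in $\mathcal D_\ell$ and all others in $\mathcal D$.

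Suppose that $\varpi$ is supported on $\mathcal D_\ell$, and let $F\ge0$ be continuous and zero on $\mathcal D_{\ell+1}$. By Mecke's formula and (18),
$$\varpi(F)\le C\limsup_n a_n^{-2}\,\mathbb E\Big[\Big(d\sum_i|z_{u_i}|^2+|\bar z|^2+a_n^2\Big)F(m_0,m'_0)\Big]=0 .$$
So $\varpi$ is supported on every $\mathcal D_\ell$.

A positive matrix maps the simplex to a set of finite diameter in Hilbert's projective metric, and contracts this metric strictly [25]. Positive diagonal matrices are isometries. Comparing with the orbit of a point of $\mathcal D$ under the same stars, we get $\bigcap_\ell\mathcal D_\ell=\mathcal D$.

We may therefore evaluate the coefficients of (18) at the points $\psi m_{u_i}$ of $\mathcal D$, with an error $o(a_n)$. The blocks now decouple, and we keep only $\mathfrak b$.

*Linear statistics.* For continuous $F$, put $w(F)=n^{-1}\sum_uF(\psi m_u)^{\mathsf T}z_u$. Along a subsequence, let
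$$\beta(F,F')=\lim_n a_n^{-2}\,\mathbb E[w(F)\cdot w(F')].$$
By Cauchy–Schwarz, $|\beta(F,F')|\le C\|F\|_{L^2(\nu)}\|F'\|_{L^2(\nu)}$. So $\beta(\cdot,F')$ is a finite vector measure.

Adding a node changes $m_u$ by $\langle\xi_uL\rangle/\langle L\rangle$, and
$$\frac1N\sum_u|\langle\xi_uL_a\rangle|^2=\langle L_a(\sigma^1)L_a(\sigma^2)R\rangle\le H^C\kappa . \tag{20}$$
With (19), this gives $w^+(F')=w(F')+o(a_n)$ in $L^2$. By Mecke's formula,
$$\beta(F,F')=\lim_n a_n^{-2}\,\mathbb E\big[F(\psi m_0)^{\mathsf T}z_0^+\cdot w(F')\big].$$
Insert (18). The term $B$ drops out because it lies in other columns. Averaging over the star shows that $\beta(\cdot,F')$ is fixed by $K_1$. Hence $\beta=0$.

*Quadratic statistics.* By Mecke's formula,
$$W(F)=\lim_n a_n^{-2}\,\mathbb E\operatorname{tr}\big(F(\psi m_0)\,z_0^+(z_0^+)^{\mathsf T}\big).$$
Insert (18) again. The terms $J_iz_{u_i}z_{u_i}^{\mathsf T}J_i^{\mathsf T}$ give $K_2W(F)$, and $B$ gives the stated source.

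After averaging over the star, the remaining terms equal
$$a_n^{-2}\,\mathbb E\frac1{n^2}\sum_{u,v}\operatorname{tr}\big(\Xi(\psi m_u,\psi m_v)\,z_uz_v^{\mathsf T}\big)+o(1)$$
for a continuous kernel $\Xi$. Approximate $\Xi$ uniformly by finite sums of products. Since $\beta=0$, these terms tend to $0$. ∎

For a function $f$ of the labels, put $\mathrm{err}(f)=\sum_{r\ge2}C^r[f]_r/\sqrt{r!}$, with $C$ a large constant. Let $\operatorname{Cov}^+$ denote the covariance given $X^+$.

**Lemma 15.** *Let $\langle f\rangle=0$ and $z_u=\operatorname{Cov}(\sigma_u,f)$, and let $u$ be a uniform old node. On $\mathcal G$, given $X$, both*
$$\operatorname{Cov}^+(\sigma_0,f)-\sum_iJ_iz_{u_i}-J_*\bar z\qquad\text{and}\qquad\operatorname{Cov}^+(\sigma_u,f)-z_u$$
*have $L^2$ norm $O(\mathrm{err}(f))+o([f]_1)$, uniformly in $f$, with $J_i,J_*$ as in (17). The same holds for $\mu'$.*

*Proof.* Note that $[f]_1^2=N^{-1}\sum_u|z_u|^2$, and that the density of the star is at most $H^C$. Coordinate $a$ of $\operatorname{Cov}^+(\sigma_0,f)$ is
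$$\frac{\langle fL_a\rangle}{\langle L\rangle}-\frac{\langle L_a\rangle\langle fL\rangle}{\langle L\rangle^2}.$$
By Lemma 8, replacing each $\langle fL_b\rangle$ by $\langle fL_b^{(1)}\rangle$ costs $O(\mathrm{err}(f))$. Next, replacing each $\langle L_b\rangle$ by $L_b(m)$ costs $o([f]_1)$, by (10) with one prescribed edge. What remains is the derivative of $T$ in the direction $z$.

Similarly,
$$\operatorname{Cov}^+(\sigma_u,f)=\frac{\langle f\xi_uL\rangle}{\langle L\rangle}-\frac{\langle\xi_uL\rangle\langle fL\rangle}{\langle L\rangle^2}.$$
Apply Lemma 8 to the coordinates of $f\xi_u$, for which $N^{-1}\sum_u[f\xi_u]_r^2=[f]_{r+1}^2$. The first term is $z_uL(m)/\langle L\rangle$, up to $O(\mathrm{err}(f))$. By (10), this is $z_u+o([f]_1)$. The second term is $o([f]_1+\mathrm{err}(f))$, by (20). ∎

The last ingredient is proved in the Appendix.

**Lemma 16.** *Let $A$ be as in (14) and $z_u=\operatorname{Cov}(\sigma_u,A)$. Then $\mathbb E[\mathbf 1_{\mathcal G}\,\mathrm{err}(A-\langle A\rangle)^2]=o(\|z\|^2)$.*

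*Proof of Proposition 12.*

*Step 1: $K_1$ has no nonzero fixed vector on $\mathfrak c$.* Take $z_u=\operatorname{Cov}(\sigma_u,A)\in\mathfrak f\oplus\mathfrak c$. Adding a node adds one bounded term to $A$. By Lemmas 15 and 16,
$$z_0^+=\sum_iJ_iz_{u_i}+J_*\bar z+\Gamma(m_0)\psi^{\mathsf T}g(Y_0(\varepsilon_0))+o(1+\|z\|). \tag{21}$$
By the same lemmas and (20), condition (19) holds with $a_n=1+\|z\|$.

Suppose that $\|z\|\to\infty$ along a subsequence. Then Lemma 14 applies with $B=0$ and gives $\|z^{\mathfrak f}\|=o(\|z\|)$. But $\|z^{\mathfrak c}\|=O(1)$ by (15), a contradiction. So $\|z\|=O(1)$.

Let $w$ be a limit point of $\mathbb E\,n^{-1}\sum_u\psi z_u\,\delta_{\psi m_u}$. It has a density in $L^2(\nu)$. Taking expectations in (21) against a test function gives
$$(w-K_1w)(F)=\mathbf E\big[L\,F(T)\cdot\Gamma(T)g(Y(\varepsilon_0))\big],$$
where $T$ is now viewed as a vector on $[j]$. Since $K_1$ is compact, the range of $I-K_1$ on $L^1(\nu)$ is closed. Letting $\varepsilon_0\uparrow\varepsilon$, we see that it contains the same measures with $Y(\varepsilon)$ in place of $Y(\varepsilon_0)$.

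Suppose that a bounded $\mathfrak c$-valued function $F$ annihilates this range. Then $\mathbf E[L\,\Gamma(T)F(T)\mid Y(\varepsilon)]=0$. By (9),
$$L\,\Gamma(T)F(T)=\Phi(Y(\varepsilon)+x),\qquad x=\sum_i\log(S^{e_i}m_i),$$
for a function $\Phi$ on $\mathbb R^j$ with $|\Phi(y)|\le Ce^{|y|}$.

The vector $x$ is independent of $Y$ and is compound Poisson with bounded jumps. On functions of this growth, convolution with its law is the exponential of a bounded operator, and is therefore invertible. So $\Phi=0$ almost everywhere, and hence $F=0$.

Thus $I-K_1$ maps $L^1(\nu)$ onto itself. By the Fredholm alternative it is injective there. Any fixed measure lies in $L^1(\nu)$ by Lemma 13, so it is zero.

*Step 2: $\mathbb E\kappa^2=O(1/n)$.* Take the field $z_u=n^{-1/2}(\operatorname{Cov}(\sigma_u,\sigma_v))_v$, for which $\|z\|^2=\mathbb E(N\kappa/n)^2$. Apply Lemma 15 to the coordinates of each $\xi_v$. Since $N^{-1}\sum_v[\xi_v]_r^2=\langle R^{r+1}\rangle$, the total error is $o(\kappa+n^{-1/2})$, by (16).

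The new columns of $z^+$ are $n^{-1/2}\Gamma(m_0)$ at node $0$. At the other nodes they are $o(n^{-1/2})$ in $L^2$, by (20).

Suppose that $n\|z\|^2\to\infty$ along a subsequence. Lemma 14, with $a_n=\|z\|$ and $B=0$, shows that the part of $\operatorname{Cov}(\sigma_u,\sigma_v)$ lying in $\mathfrak f$ in the first index contributes $o(\|z\|)$. By the symmetry between $u$ and $v$, the same holds for the second index. The remaining part contributes $O(n^{-1/2})$ by (15), a contradiction.

*Step 3: $K_2$ has no nonzero fixed vector on $\mathfrak c$.* Apply Lemma 14 to the same field, with $\mathfrak b=\mathfrak c$, $a_n=n^{-1/2}$ and $B=\Gamma(m_0)$. This is allowed by Steps 1 and 2. We obtain a finite positive semidefinite measure $W$ with
$$W=K_2W+W_0,$$
where the density of $W_0$ is positive definite on $\mathfrak c$ at $\nu$-almost every point.

Since $K_2$ preserves positive semidefiniteness, $\sum_\ell K_2^\ell W_0\le W$. Hence $\sum_\ell K_2^\ell W'$ converges whenever $-CW_0\le W'\le CW_0$, and every such $W'$ lies in the range of $I-K_2$. These measures are dense in $L^1(\nu)$. Compactness and the Fredholm alternative conclude as in Step 1.

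*Step 4: the two posteriors agree at order $1/n$.* Now neither operator has a nonzero fixed vector on any block. Apply Lemma 14 to the covariance field of $\mu'$, exactly as in Step 2. If $n\|z\|^2\to\infty$, it gives $\|z\|=o(\|z\|)$, which is absurd. So $\mathbb E\kappa'^2=O(1/n)$.

Next let $z_u\in\mathfrak f\oplus\mathfrak f'\oplus\mathfrak c$ consist of the $\mathfrak f$-component of $m_u$, the $\mathfrak f'$-component of $m'_u$, and $\psi'm'_u-\psi m_u$. This is a linear function of $(m_u,m'_u)$ that vanishes exactly on $\mathcal D$. By (10), $z_0^+$ is the same function of $(T,T')$, up to $O(\kappa+\kappa')$.

If every $(m_u,m'_u)$ is replaced by the point $\psi m_u$ of $\mathcal D$, then $(T,T')\in\mathcal D$. Integrating the derivatives along the segment between the two configurations gives (18), with $B=0$ and error $O(n^{-1/2})$. Lemma 8 applied to $\xi_u$ bounds the left side of (19) by $C\,\mathbb E(\kappa^2+\kappa'^2)=O(1/n)$. So Lemma 14 again excludes $n\|z\|^2\to\infty$. We have proved that
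$$\mathbb E(\kappa^2+\kappa'^2)+\|z\|^2=O(1/n). \tag{22}$$

*Step 5: the divergence.* Let $D_N$ be the divergence of $P$ from $Q$ given $N$ nodes. Under $Q$, given the strength of the channel, the observation is a function of $N$ independent variables. The $u$-th variable consists of the label and noise of $u$, and of the randomness generating the edges $uv$ with $v>u$.

The observation with node $u$ deleted does not depend on the $u$-th variable. Tensorization of entropy [26, Theorem 4.10], applied to $dP/dQ$, and Jensen's inequality therefore give $D_N\le N(D_N-D_{N-1})$. By Mecke's formula and the chain rule,
$$D(P\|Q)\le n\,\mathbb E\,D\big(\langle L\rangle\,\Omega\ \big\|\ \langle L'\rangle'\,\Omega\big).$$

The inner divergence is always $O(1+N/n)$, so we may restrict to $\mathcal G$. There we bound it by the $\chi^2$-divergence $\int(\langle L\rangle-\langle L'\rangle')^2/\langle L'\rangle'\,d\Omega$. Since $L(m)=L'(m')$ when all pairs lie in $\mathcal D$,
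$$|L(m)-L'(m')|\le H^C\Big(\sum_i|z_{u_i}|+|\bar z|\Big).$$
By (10) and (22), $D(P\|Q)=O(1)$. Discarding the channel and the second edge type completes the proof. ∎

To return to simple graphs we need one more lemma, proved in the Appendix.

**Lemma 17.** *Let $\theta=(\pi,S)$ be positive, and suppose that $\mathbb P^n_\theta$ is close to $\mathbb P^n_{\pi^n,P^n}$, where $(\pi^n,P^n)\in\Theta^\ell$. Along a subsequence, $\mathcal X(S)$ is close to $\mathcal X(S')$ for a model $(\pi',S')$ with at most $\ell$ labels. If $(\pi^n,nP^n)$ is a fixed model, it can be taken as $(\pi',S')$.*

*Proof of Theorem 3.* It suffices to find, inside any subsequence of $\mathcal N$, a further one along which the conclusion holds. By Lemma 17, we may assume that $\mathcal X(S)$ and $\mathcal X(S')$ are close, and we use nothing else.

By Propositions 10 and 12, the two laws with Poisson$(\alpha n)$ nodes and edge rates $\beta S/n$ and $\beta S'/n$ have bounded divergence, for some $\alpha,\beta>\sqrt t$. By (6), the first is contiguous to the second.

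Keep $n'=\lfloor\sqrt t\,n\rfloor$ nodes, thin the edges to rates $tS/n'$ and $tS'/n'$, and merge multiple edges. Replacing the edge probabilities $1-e^{-x}$ by $x$ costs a divergence $O(n^{-3})$ per pair. So the resulting laws are within $o(1)$ in total variation of $\mathbb P^{n'}_{t\theta}$ and $\mathbb P^{n'}_{t\theta'}$. Exchanging the two models gives mutual contiguity. ∎

## V. Proof of the Threshold Theorem

### A. Non-overestimation

This argument is the one in [3], which follows [27], and it holds for all parameter values. On $\{\hat k_{\rm KT}=k\}$ we have $\mathrm{KT}_{k_0}\le e^{\operatorname{pen}(k_0,n)-\operatorname{pen}(k,n)}\mathrm{KT}_k$. Since $\mathrm{KT}_k$ is a probability distribution, Proposition 1 and (1) give
$$\mathbb P^n_{t\theta}(\hat k_{\rm KT}=k)\le Cn^{-1-\zeta/2-(k-k_0-1)},\qquad k>k_0 .$$
This is summable in $k$ and $n$. By the Borel–Cantelli lemma, $\hat k_{\rm KT}\le k_0$ eventually almost surely.

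### B. Non-underestimation

Let $t>t_\ell$ and $k\le\ell$. For each labeling and graph, the complete likelihood is maximized at the empirical frequencies. These range over a set $\Theta^k_n\subset\Theta^k$ of cardinality at most $n^C$. Summing over labelings,
$$\mathrm{KT}_k(G)\le\sum_{(\pi',P')\in\Theta^k_n}\mathbb P^n_{\pi',P'}(G).$$
On $\{\hat k_{\rm KT}=k\}$, Proposition 1 gives $\mathbb P^n_{t\theta}(G)\le n^C\mathrm{KT}_k(G)$. Therefore
$$\mathbb P^n_{t\theta}(\hat k_{\rm KT}=k)\le n^C\sum_{(\pi',P')\in\Theta^k_n}\operatorname{aff}\big(\mathbb P^n_{t\theta},\mathbb P^n_{\pi',P'}\big),$$
which is exponentially small by (2). Together with Subsection A, this proves Theorem 2(a).

### C. Impossibility below the threshold

Let $t<t_\ell$. By (2) and Lemma 17, for some $t'>t$ the experiment $\mathcal X(t'S)$ is close, along a subsequence, to that of a model with at most $\ell$ labels. By Proposition 10(b), we may take this model positive, after lowering $t'$ slightly.

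The proof of Theorem 3, with the factor $t/t'$, now gives a positive model $\theta'$ with at most $\ell$ labels that is mutually contiguous with $t\theta$ along a subsequence. Applying contiguity to the event $\{\tilde k>\ell\}$ proves Theorem 2(b).

### D. Location of the thresholds

If $t_\ell>0$, then Lemma 17 and Proposition 10(a) give an equitable partition with at most $\ell$ classes.

Conversely, take such a partition and put $\Delta=S-\bar S$. Condition on the classes of all nodes, and let $\sigma,\sigma'$ be conditionally independent labelings. The $\chi^2$-divergence of $t\theta$ from its quotient is at most
$$C\,\mathbb E\exp\Big\{\frac t{2n}\sum_{u,v}\frac{\Delta_{\sigma_u\sigma_v}\Delta_{\sigma'_u\sigma'_v}}{\bar S_{\sigma_u\sigma_v}}\Big\}.$$
The rows of $\Delta$ have mean zero on each class. So the exponent is at most $Ct|\sum_ux_u|^2/n$, where the vectors $x_u=\sigma_u\otimes\sigma'_u-\mathbb E[\sigma_u\otimes\sigma'_u]$ are independent, bounded and centered. By Hoeffding's inequality, the expectation is bounded for small $t$. The affinity is then bounded below, and $t_\ell>0$.

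To prove (3), let $\pi_{\min}=\min_a\pi_a$. Fix a labeling $\sigma$ in which every community has at least $\pi_{\min}n/2$ nodes; the other labelings form a negligible event. Fix also a labeling $\sigma'$ with $k_0-1$ labels, and a matrix $P'$.

Each community $a$ contains a set $U_a$ of at least $\pi_{\min}n/2k_0$ nodes on which $\sigma'$ is constant. Two of these sets, $U_a$ and $U_b$, have the same value of $\sigma'$. Choose $c$ with $|\sqrt{S_{ac}}-\sqrt{S_{bc}}|\ge d_S$. On one of $U_a\times U_c$ and $U_b\times U_c$, the square roots of the two edge probabilities differ by at least $\frac12d_S\sqrt{t/n}$.

By the Hellinger bound, the affinity of the two conditional laws is at most
$$\exp\Big\{-(1-o(1))\frac{t\,d_S^2\pi_{\min}^2}{64k_0^2}\,n\Big\}.$$
Summing over at most $k_0^{2n}$ pairs of labelings proves (3), and completes the proof of Theorem 2. ∎

*Proof of Corollary 4.* Suppose that $t_{\rm rec}<t^*$. By Lemma 17 and Proposition 10(a), for some $t>t_{\rm rec}$ the visible partition of $t\theta$ has fewer than $k_0$ classes along a subsequence. It is invariant under all permutations of the labels, so it has a single class. All vectors with zero sum are thus invisible in $\mathcal X(tS)$.

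Outside a negligible event, the joint law of labels and graph under $\mathbb P^n_{t\theta}$ is at most $n^C$ times its Poisson version. Weak recovery therefore fails along the subsequence, a contradiction. So $t^*\le t_{\rm rec}$.

Now let $t<t_{\rm rec}$, and let $\Delta=S-\bar S$ for the partition with one class. A posterior sample fails to achieve weak recovery along some subsequence, and along it $\mathbb E\sum_{u,v}\langle\Delta_{uv}\rangle^2=o(n^2)$. Reveal the pairs of nodes one at a time. By the chain rule and Jensen's inequality, the divergence from the Erdős–Rényi graph is at most $Cn^{-1}\mathbb E\sum_{u,v}\langle\Delta_{uv}\rangle^2=o(n)$. Hence $t\le t_1$. ∎

## VI. Discussion

We have shown that the estimation of the number of communities has a sharp threshold at bounded degree, and that the KT estimator attains it without knowing the parameters or a bound on the order. This answers the last question of [3] for all positive connectivity matrices. Theorem 3 also explains why a logarithmic penalty costs nothing here: there is no interval of degrees on which two positive models are asymptotically singular but have divergence $o(n)$.

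Several questions remain. The thresholds are characterized by (2), and we do not obtain a closed formula in general. We say nothing at $t=t_\ell$. We do not show that the upper limit in (2) is a limit, so the contiguity in Theorem 2(b) holds along a subsequence, which is enough to rule out consistency. The true matrix is assumed positive, although its competitors are unrestricted. Finally, we have no efficient way to compute $\hat k_{\rm KT}$, and it is open which of the thresholds $t_\ell$ can be reached in polynomial time.

## Appendix: Proofs of auxiliary results

*Proof of Lemma 5.* Call *profile* the numbers of nodes with each label and of edges of each type between each pair of labels. Outside a negligible event, the profile is within $\gamma n$ of its mean.

Given such a profile, we may sort the labels. The positions of the $O(n)$ edges and the Gaussian endpoints are then independent. The bounded differences and Gaussian concentration inequalities [26] show that a deviation of $\gamma n$ from the conditional mean is negligible. Two such profiles can be coupled at expected edit distance $O(\gamma n)$, so their conditional means differ by $O(\gamma n)$. The remaining profiles contribute $o(1)$ to the comparison with $\mathbb E\Psi$. ∎

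*Proof of Lemma 8.* For independent uniform nodes $u_1,\dots,u_r$,
$$\mathbb E\,|\langle f\,\xi_{u_1}\otimes\dots\otimes\xi_{u_r}\rangle|^2=[f]_r^2 .$$
A term of $L_a^{(r)}$ takes $i$ factors $\xi_{u}$ from distinct edges of the star, and $r-i$ factors $\rho(\xi)$ from the exponential. Its coefficient is at most $H^CC^r/(r-i)!$.

Given $d$, the endpoints of the edges are independent and uniform. Also, $\rho(\xi)$ is $N/n$ times an average over a uniform node. By Jensen's inequality, the norm in the lemma is at most
$$C^r[f]_r\sum_{i\le r}\frac1{(r-i)!}\Big\|H^C\binom di\Big\|_{L^2(\Omega)} .$$
Since $\binom di^2\le2^d\binom di$ and $d$ is Poisson, the last norm is at most $C^{i+1}/\sqrt{i!}$. The claim follows from $i!(r-i)!\ge2^{-r}r!$. ∎

*Proof of Lemma 11.* For a signed measure $\lambda$ and a positive measure $q$, let $\chi(\lambda,q)=\int(d\lambda)^2/dq$. We claim that
$$\chi(\lambda\mathsf W_\eta,q\mathsf W_\eta)\le\chi(\lambda\mathsf W,q\mathsf W)$$
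for all $\lambda,q$ on $[j]$. We may normalize $q$ and subtract a multiple of it from $\lambda$, so that $\lambda$ has sum zero.

The right side is then at least $\|\lambda\mathsf W\|_1^2\ge c|\lambda|^2$. If $p_A$ is the density of row $A$ of $\mathsf W_\eta$, the left side is at most $|\lambda|^2\sum_{A,B}\int(p_A-p_1)^2/p_B$. This sum tends to $0$ with $\eta$, which proves the claim.

Now replace the channels one node at a time, conditioning on all other data. For two laws $P,Q$, take $\lambda=P-Q$ and $q=P+Q$. Then $\chi=2-4\int dP\,dQ/(dP+dQ)$, and the integral is within a factor $2$ of the affinity. For the second assertion, take $q=P$ and $\lambda=(f\cdot\sigma_u)P$, for which $\chi=\mathbb E(f\cdot m_u)^2$. ∎

*Proof of Lemma 16.* Fix a large constant $\Lambda$, condition on $X\in\mathcal G$, and put $f=A-\langle A\rangle$. Increasing $h$ by $\Lambda/N$ amounts to observing $x=\sqrt{\Lambda/N}\,\xi+\text{standard Gaussian noise}$. Let
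$$\ell(x,\sigma)=\exp\big\{\sqrt{\Lambda/N}\,\xi\cdot x-\Lambda|\xi|^2/2N\big\}.$$
In what follows, norms refer to the standard Gaussian law. The density $\langle\ell\rangle$ of $x$ satisfies $\|\langle\ell\rangle\|_2^2=\langle e^{\Lambda R}\rangle\le4$ for large $n$, by (16).

Let $p$ be the projection of $\langle f\ell\rangle$ on the $r$-th Wiener chaos. Then
$$\mathbb E[f\,p(x)\mid X]=\|p\|_2^2=\Lambda^r[f]_r^2/r!\,.$$
By Cauchy–Schwarz and hypercontractivity [28, Theorem 5.10],
$$\mathbb E[p(x)^2\mid X]\le2\|p\|_4^2\le2\cdot3^r\|p\|_2^2 .$$
Let $V$ be the variance of $\mathbb E[A\mid X,x]$ given $X$. Another application of Cauchy–Schwarz gives $[f]_r^2\le2\,r!\,(3/\Lambda)^rV$. Hence $\mathrm{err}(f)^2\le C\Lambda^{-2}V$, with $C$ independent of $\Lambda$.

On $\mathcal G$ we have $\Lambda/N\le2\Lambda/n$. Shifting the exponential variable $h$ by at most $2\Lambda/n$ increases its density by a factor at most $e^{2\Lambda/\sqrt n}$. So (4), for the fine channel, gives $\mathbb E[\mathbf 1_{\mathcal G}V]\le3\Lambda\|z\|^2$ for large $n$. The expectation in the lemma is thus at most $C\Lambda^{-1}\|z\|^2$, and $\Lambda$ is arbitrary. ∎

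*Proof of Lemma 17.* Along a subsequence, $\pi^n\to\pi'$ and $nP^n\to S'$ with entries in $[0,\infty]$. Keep only the set $I$ of labels with $\pi'_a>0$. On $I\times I$ the matrix $S'$ is finite, since otherwise the number of edges would separate the two laws exponentially.

Under the second law, call a node *exceptional* if its label is outside $I$, or if it lies on an edge between labels $a,b\in I$ with $S'_{ab}=0$. For each $\gamma>0$, having more than $\gamma n$ exceptional nodes is negligible.

Take the minimum of the two graph laws, and attach labels from the posterior of the second. We can restrict this measure to graphs with at most $Cn$ edges and $o(n)$ exceptional nodes, and then to one fixed exceptional set $U$. There are $e^{o(n)}$ choices for $U$, so the mass remains $e^{-o(n)}$.

Delete $U$. The image measure is dominated by the first law on $n-|U|$ nodes. It is also dominated by the second law on these nodes, restricted to configurations with no exceptional node.

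On graphs with at most $Cn$ edges, each of these is at most $e^{o(n)}$ times the corresponding law $\mathcal X(S)$ or $\mathcal X(S')$ conditioned on $N=n-|U|$. This last event has probability $e^{-o(n)}$, so the two experiments are close. ∎
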